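\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\actson}{\curvearrowright}
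\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\bH}{\operatorname{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\module}{\operatorname{mod}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathord{\operatorname{id}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Sfactor}{\mathscr{S}_{\text{\rm factor}}}
\newcommand{\Sequiv}{\mathscr{S}_{\text{\rm equiv}}}

\begin{document}
\begin{center}
{\LARGE\bf Actions of arbitrary non-amenable groups with\vspace{0.5ex}\\
trivial fundamental group and prescribed\vspace{0.5ex}\\ outer automorphism group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that every non-amenable countable group $\Gamma$ has a free ergodic probability measure preserving action whose II$_1$ factor $\rL^\infty(X)\rtimes\Gamma$ has trivial fundamental group. This settles a conjecture of Popa and Vaes. We obtain continuum many such factors up to stable isomorphism, and we prescribe at the same time the outer automorphism group of the orbit equivalence relation: it can be trivial, any locally compact second countable group, or any closed subgroup of $S_\infty$. We also show that every countable subgroup of the fundamental group of $\cR(\Gamma\actson X)$ is the fundamental group of the factor and of the equivalence relation of another action of $\Gamma$. These results follow from a single theorem on extensions of non-amenable equivalence relations.
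\end{abstract}

\section{Introduction}

A free ergodic probability measure preserving (p.m.p.) action $\Gamma\actson X$ of an infinite countable group gives rise to an orbit equivalence relation $\cR=\cR(\Gamma\actson X)$ and to a II$_1$ factor $M=\rL^\infty(X)\rtimes\Gamma$. Their symmetries are recorded by the \emph{fundamental groups} $\cF(\cR)\subset\cF(M)\subset\R_+$ (\cite{MvN}) and by the \emph{outer automorphism groups} $\Out(\cR)$ and $\Out(M)$. When $\Gamma$ is amenable, no choice of action reduces these symmetries: $\cR$ and $M$ are hyperfinite (\cite{OW}, \cite{C-inj}) and both fundamental groups equal $\R_+$. This paper is about the converse question, whether a non-amenable group can force symmetries on all of its actions.

Following Popa and Vaes, write $\Sfactor(\Gamma)$ and $\Sequiv(\Gamma)$ for the sets of groups $\cF(M)$ and $\cF(\cR)$ obtained as the action of $\Gamma$ varies. They proved in \cite{PV-F} that for $\Gamma=\F_\infty$ these sets contain all countable and many uncountable subgroups of $\R_+$, and that $\Out(\cR)$ can moreover be any totally disconnected unimodular locally compact group. In the introduction of the sequel \cite{PV-fund}, they conjectured that
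$$\{1\}\in\Sfactor(\Gamma)\quad\text{for every non-amenable group $\Gamma$.}$$
The conjecture is known for several classes of groups. These include free groups (\cite{P-Betti}, \cite{PV-F}; in finite rank every action works, by \cite{PV-Cartan}), ICC groups with an infinite normal subgroup with the relative property (T) (\cite{P-strong2}), many direct products (\cite{P-gap}) and many free products (\cite{IPP}, \cite{PV-fund}). Each proof starts from a structural hypothesis on $\Gamma$, which supplies a deformation or a rigid subgroup.

We prove the conjecture in general, and we control the outer automorphism groups as well. As in \cite{V-lc}, a Polish group is a \emph{centralizer group} if it is isomorphic to the group of measure preserving transformations commuting with some ergodic p.m.p.\ action of a countable group. By \cite{PV-emb} and \cite{V-lc}, this class contains all locally compact second countable groups, all closed subgroups of $S_\infty$ and the unitary groups of all von Neumann algebras with separable predual.

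\begin{theorem}\label{thm.A}
Let $\Gamma$ be any non-amenable countable group and let $\cG$ be any centralizer group, for instance $\cG=\{1\}$. Then $\Gamma$ has a continuum of free ergodic p.m.p.\ actions $\Gamma\actson X_i$ for which $\cR_i=\cR(\Gamma\actson X_i)$ and $M_i=\rL^\infty(X_i)\rtimes\Gamma$ satisfy the following.
\begin{itemize}
\item $\cF(M_i)=\cF(\cR_i)=\{1\}$.
\item $\Out(\cR_i)\cong\cG$ as topological groups, and $\Out(M_i)\cong\bH^1(\cR_i)\rtimes\cG$, where $\bH^1$ is the first cohomology group with values in $\T$.
\item No two of the $M_i$ are stably isomorphic.
\end{itemize}
\end{theorem}

So an infinite group is non-amenable if and only if it has a free ergodic p.m.p.\ action with $\cF(M)=\{1\}$, and also if and only if it has one with $\Out(\cR)=\{1\}$. Actions with $\Out(\cR)=\{1\}$ had been found for higher rank lattices (\cite{gefter}, \cite{furman}), for certain products (\cite{MS}), for groups with relatively rigid subgroups (\cite{IPP}, \cite{PV-Bern}), for $\F_\infty$ (\cite{PV-F}) and then for all non-amenable free products (\cite{gab}). Deprez \cite{deprez} realized all unimodular locally compact second countable groups as $\Out(\cR)$, using acting groups designed for that purpose.

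Our second result says that, for a given non-amenable group, a fundamental group can always be cut down to any of its countable subgroups.

\begin{theorem}\label{thm.B}
Let $\Gamma$ be a non-amenable countable group. Every countable subgroup of a member of $\Sequiv(\Gamma)$ belongs to $\Sequiv(\Gamma)$ and to $\Sfactor(\Gamma)$, and a single action realizes it in both sets.
\end{theorem}

For $n\geq3$, the group $\Q_+$ belongs to $\Sequiv(\Z^n\rtimes\SL_n(\Z))$ by \cite[Theorem 1.3]{PV-fund}. Hence every subgroup of $\Q_+$ is the fundamental group of a factor and of an equivalence relation given by a free ergodic action of $\Z^n\rtimes\SL_n(\Z)$. This confirms a second prediction made in the introduction of \cite{PV-fund}.

Both theorems come from a statement in which no acting group appears. An \emph{extension} of $\cR$ is a p.m.p.\ equivalence relation with a class-bijective factor map onto $\cR$. If $\cR$ is given by a free action of $\Gamma$, so is each of its extensions. We write $\cR^\infty$ for the infinite amplification of $\cR$, and $\module\theta$ for the constant by which $\theta\in\Aut(\cR^\infty)$ scales the measure.

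\begin{theorem}\label{thm.C}
Let $\cR$ be a non-amenable II$_1$ equivalence relation, $\cG$ a centralizer group, $G$ a countable group and $\sigma:G\to\Out(\cR^\infty)$ a homomorphism. Then $\cR$ has an ergodic extension $\widetilde\cR$ such that
$$\Out(\widetilde\cR^\infty)\cong\cG^G\rtimes G\;,$$
with $\module$ equal to $1$ on $\cG^G$ and to $\module\circ\,\sigma$ on $G$. The II$_1$ factor $M=\rL(\widetilde\cR)$ satisfies
$$\cF(M)=\cF(\widetilde\cR)=\module(\sigma(G))\quad\text{and}\quad\Out(M)\cong\bH^1(\widetilde\cR)\rtimes\Out(\widetilde\cR)\;.$$
\end{theorem}

The fundamental groups produced in this way are countable. We do not address the question of which groups $\Gamma$ admit uncountable ones.

The general plan is that of \cite{PV-F}: rigidity and separability leave only countably many candidates for a symmetry, and these are destroyed by generic choices. Separability arguments of this kind originate in \cite{C-fund}; see also \cite{P-Betti} and \cite{GP}. In \cite{PV-F} and \cite{gab}, the generic choices are new free generators, which an arbitrary group does not have. We keep the group fixed and enlarge the space instead.

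In Section \ref{sec.basic}, we extend a given space $X$ so that all of $\rL^\infty(X)$ becomes a rigid subalgebra. The construction rests on the theorem of Gaboriau and Lyons \cite{GL}. It is an affine variant of Epstein's co-induction \cite{epstein}, and it strengthens the weak form of rigidity that Ioana obtained for all non-amenable groups in \cite[Theorem 4.3]{ioana}. Rigid actions with non-rigid quotients first appeared in \cite{IV}. In Section \ref{sec.nosym}, we alternate such extensions with Bernoulli extensions over suitable hyperfinite subrelations, and prove that the inverse limit has no unwanted symmetries. The group $\cG$ is inserted in Section \ref{sec.prescribed}. In Section \ref{sec.factor}, the inverse limit itself serves as a deformation of the II$_1$ factor, and we complete the proofs of the three theorems.

\section{Notations and preliminaries}

Measure spaces are standard and $\sigma$-finite, equivalence relations are countable and measure preserving, and null sets are neglected. Each of our spaces $Y$ comes with one equivalence relation $\cR_Y$. We write $y\sim y'$ for equivalent points, $[y]$ for the class of $y$, $[\cR_Y]$ for the full group, $[[\cR_Y]]$ for the full pseudogroup and $\rL(\cR_Y)$ for the von Neumann algebra (\cite{FM}). The measure of $U\subset Y$ is denoted by $\eta(U)$. We call $Y$ a \emph{II$_1$ space}, resp.\ a \emph{II$_\infty$ space}, if it is non-atomic, $\cR_Y$ is ergodic and $\eta(Y)$ equals $1$, resp.\ $\infty$. We put $\N=\{1,2,\ldots\}$.

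The amplification of $X$ is $X^\infty=X\times\Z$, where $(x,n)\sim(x',n')$ if and only if $x\sim x'$. For a II$_1$ space $X$, the homomorphism $\module:\Out(\cR_{X^\infty})\to\R_+$ has kernel $\Out(\cR_X)$ and image $\cF(\cR_X)$.

\subsection*{Extensions and charts}

An \emph{extension} $Y'\to Y$ is a measure preserving map that sends each class bijectively onto a class. Elements of $[[\cR_Y]]$ and subrelations of $\cR_Y$ lift canonically to $Y'$, and we keep the same symbol for the lift. This gives a trace preserving inclusion $\rL(\cR_Y)\subset\rL(\cR_{Y'})$. The fibers over equivalent points are canonically identified, together with their conditional measures. So for a class $O\subset Y$, the set $Y'_O$ of classes lying over $O$ is a probability space, and we write the points of $Y'$ as pairs $(y,\kappa)$ with $\kappa\in Y'_{[y]}$. Inverse limits of extensions are extensions. The same holds for countable fiber products, which always carry the relatively independent measure. If $\widehat Y\to Y$ is another extension, we call $\widehat Y\times_YY'\to\widehat Y$ a \emph{base change} of $Y'\to Y$.

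Let $X$ be a II$_1$ space and $Y$ a II$_\infty$ space. An \emph{$X$-chart} on $Y$ is a map $q:U_q\to X$, defined on a subset of $Y$ with $0<\eta(U_q)<\infty$, that is an extension when $U_q$ carries the restricted relation and the normalized measure. The lift of $h\in[\cR_X]$ to $U_q$ is denoted by $h^q$. The chart induces an embedding $\beta_q:\rL(\cR_X)\to\rL(\cR_Y)$ with $\beta_q(1)=1_{U_q}$ and $\Tr\circ\beta_q=\eta(U_q)\,\tau$.

For $y\in Y$, let $\bar q(y)$ be the class $q([y]\cap U_q)$. Two $X$-charts are \emph{equivalent}, written $q\approx q'$, if $\bar q=\bar q'$. This happens exactly when $q'=q\circ\vphi$ for a bijection $\vphi:U_{q'}\to U_q$ in $[[\cR_Y]]$. By ergodicity,
\begin{equation}\label{eq.dichotomy}
q\not\approx q'\quad\Longrightarrow\quad\bar q(y)\neq\bar q'(y)\;\;\text{for almost every $y\in Y$.}
\end{equation}
An extension $X'\to X$ pulls back along $q$ to the extension
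$$q^*X'=\{(y,\kappa)\mid y\in Y,\ \kappa\in X'_{\bar q(y)}\}$$
of $Y$, whose restriction over $U_q$ is $U_q\times_XX'$.

\subsection*{Co-induction along a group of symmetries}

Let $G$ be a countable group. A \emph{$G$-structure} on $X$ is a family $(\theta_g)_{g\in G}$ of measure scaling automorphisms of $\cR_{X^\infty}$ with $\theta_e=\id$ and $\theta_g\theta_s(y)\sim\theta_{gs}(y)$. So it lifts a homomorphism $G\to\Out(\cR_{X^\infty})$. A \emph{$G$-extension} is an extension between spaces with $G$-structures whose amplification intertwines the $\theta_g$. The scaling constants are then the same on both spaces. Fiber products and inverse limits of $G$-extensions are $G$-extensions.

Let $X$ be a II$_1$ space with a $G$-structure, $p:X\times\{0\}\to X$ the obvious chart on $X^\infty$, and $X'\to X$ any extension. The fiber product of the extensions $(p\theta_s)^*X'$, $s\in G$, consists of the points $(y,(\kappa_s)_{s\in G})$ with $\kappa_s\in X'_{\bar p(\theta_sy)}$. It is the amplification of an extension of $X$, which we denote by $\Coind X'$. The formula
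$$\theta_g(y,(\kappa_s)_s)=(\theta_gy,(\kappa_{sg})_s)$$
turns $\Coind X'\to X$ into a $G$-extension. It factors through $X'$, by means of the coordinate $s=e$.

\subsection*{Relative mixing}

Let $Y'\to Y$ be an extension, with conditional expectation $\bE_Y$. For $f,f'\in\rL^\infty(Y')$ and $(y,y')\in\cR_Y$, put
$$\cov_{f,f'}(y,y')=\int_{Y'_{[y]}}f(y,\kappa)f'(y',\kappa)\,d\kappa-(\bE_Yf)(y)\,(\bE_Yf')(y')\;.$$
Subrelations $\cS\subset\cR_Y$ are allowed to live on a subset of $Y$. For a finite set $\Psi\subset[\cR_Y]$, put
$$\cS[\Psi]=\{(y,y')\in\cR_Y\mid(\psi y,\psi'y')\in\cS\;\text{for some}\;\psi,\psi'\in\Psi\}\;.$$

\begin{definition}\label{def.mixing}
\begin{enumerate}
\item The extension $Y'\to Y$ is \emph{mixing relative to $\cS$} if the following holds. For all $f,f'\in\rL^\infty(Y')$, every $U\subset Y$ of finite measure and every $\eps>0$, there are $U_0\subset U$ with $\eta(U\setminus U_0)<\eps$ and a finite set $\Psi$ such that $|\cov_{f,f'}|\leq\eps$ on $\cR_Y|_{U_0}\setminus\cS[\Psi]$. It is \emph{mixing} if this holds with $\cS$ the equality relation.
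\item A \emph{local group} on $Y$ is a countably infinite group $T$ acting freely, by elements of $[[\cR_Y]]$, on a set $U$ with $0<\eta(U)<\infty$. It \emph{escapes} $\cS$ if for every finite set $\Psi\subset[\cR_Y]$,
$$\inf_{t\in T}\eta(\{y\in U\mid(ty,y)\in\cS[\Psi]\})=0\;.$$
\item The extension $Y'\to Y$ is \emph{$T$-ergodic} if every $T$-invariant function on the preimage of $U$ comes from a function on $U$.
\end{enumerate}
\end{definition}

We have $|\cov_{f,f'}(y,y')|^2\leq\bE_Y(|f|^2)(y)\,\bE_Y(|f'|^2)(y')$. So it suffices to check 1 for $f,f'$ in a set whose $\rL^\infty(Y)$-span is $\rL^2$-dense over every set of finite measure. It follows that relative mixing is preserved by base change, with $\cS$ replaced by its lift. It is also preserved by pull-back along a chart $q$, since finitely many translates of $U_q$ cover most of any set of finite measure.

In 2, it suffices to take $\Psi$ inside a countable subgroup $\Sigma\subset[\cR_Y]$ that generates $\cR_Y$. Indeed, on most of $U$, an element of $[\cR_Y]$ agrees piecewise with finitely many elements of $\Sigma$. In particular, if $T$ escapes $\cS$, the same holds for their lifts to any extension. Every local group escapes the equality relation, because $\sum_{t\in T}\eta(\{y\in U\mid\psi ty=\psi'y\})\leq\eta(U)$.

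\begin{lemma}\label{lem.Terg}
Let $T$ be a local group on $Y$. Compositions and inverse limits of $T$-ergodic extensions are $T$-ergodic. Suppose that $Y'\to Y$ is a countable fiber product of extensions, each of which is mixing relative to some subrelation that $T$ escapes. Then $Y'\to Y$ and all of its base changes are $T$-ergodic.
\end{lemma}
\begin{proof}
Conditional expectations preserve $T$-invariance, so the first statement follows from martingale convergence. For the second one, the hypothesis is stable under base change and we can add the factors one at a time. So assume that $Y'\to Y$ is mixing relative to $\cS$ and that $T$ escapes $\cS$. Let $f$ be a $T$-invariant function on the preimage of $U$, with $|f|\leq1$ and $\bE_Yf=0$. For every $t\in T$,
$$\|f\|_2^2=\int_U\cov_{f,\bar f}(ty,y)\,d\eta(y)\;.$$
Given $\eps>0$, take $U_0$ and $\Psi$ as in Definition \ref{def.mixing}. Then take $t$ such that $(ty,y)\in\cS[\Psi]$ holds on a set of measure less than $\eps$. We get $\|f\|_2^2\leq\eps\eta(U)+3\eps$. Hence $f=0$.
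\end{proof}

The full group of a II$_1$ space contains an ergodic transformation (\cite[Theorem 3.5]{kechris}), and this generates a local group. So extensions of II$_1$ spaces that are built from mixing extensions by compositions and countable fiber products are ergodic.

\subsection*{Rigid inclusions and free subrelations}

Let $M$ be a II$_1$ factor with separable predual. Unit vectors $\xi_i$ in Hilbert $M$-bimodules are \emph{almost central} if $\|x\xi_i-\xi_ix\|\to0$ for all $x\in M$. They are \emph{almost tracial} if the functionals $x\mapsto\langle x\xi_i,\xi_i\rangle$ and $x\mapsto\langle\xi_ix,\xi_i\rangle$ tend to $\tau$ in norm. An inclusion $A\subset M$ is \emph{rigid} (\cite[Section 4]{P-Betti}) if, for every sequence with both properties, the distance from $\xi_i$ to the space of $A$-central vectors tends to $0$.

Rigidity survives when $A$ is made smaller, when $A$ is unitarily conjugated and when $M$ is made larger. Two commuting rigid subalgebras generate a rigid subalgebra, because the projections onto their spaces of central vectors commute. The only example we need is $\rL^\infty(\T^2)\subset\rL^\infty(\T^2)\rtimes\F_2$, which is rigid for every embedding $\F_2\subset\SL_2(\Z)$ (\cite{burger}, \cite[Proposition 5.1]{P-Betti}).

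Non-amenability enters through the following theorem. The \emph{Bernoulli extension} $B\to X$ has the fiber $[0,1]^O$ over a class $O$. It is clearly mixing.

\begin{theorem}[\cite{GL}, \cite{BHI}, \cite{MT}]\label{thm.GL}
If $X$ is a II$_1$ space with $\cR_X$ non-amenable, then $[\cR_B]$ contains a copy of $\F_2$ that acts freely and whose two generators act ergodically.
\end{theorem}

The existence of a free ergodic action of $\F_2$ inside $[\cR_B]$ is \cite[Theorem A]{BHI}, which extends \cite{GL} from groups to equivalence relations. The orbit relation of this action is ergodic and treeable of cost $2$. By the main theorem of \cite{MT}, every such relation is induced by a free action of $\F_2$ in which each generator is ergodic. We use this refinement only to realize non-trivial groups $\cG$.

\section{Construction of the basic extension}\label{sec.basic}

\begin{proposition}\label{prop.sharp}
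Let $X$ be a II$_1$ space such that $[\cR_X]$ contains a freely acting copy of $\F_3$. There is a mixing extension $X^\sharp\to X$ for which the inclusion $\rL^\infty(X)\subset\rL(\cR_{X^\sharp})$ is rigid. Moreover, $\rL^\infty(X^\sharp)$ contains a unitary $v$ with $\bE_Xv=0$.
\end{proposition}
\begin{proof}
Let $a,b,c$ be the free generators. Fix an embedding $\rho:\F_3\to\SL_2(\Z)$ onto a Schottky group, so that all non-trivial elements of the image are hyperbolic. Then $\F_3$ acts freely on the set $\Z^2\setminus\{0\}$ of non-trivial characters of $\T^2$. Fix also a Borel injection $\iota:X\to\T^2$. Define the fiber of $X^\sharp$ over a class $O$ as the set of maps $w:O\to\T^2$ that satisfy
\begin{equation}\label{eq.affine}
w(ay)=\rho(a)w(y)\;,\quad w(by)=\rho(b)w(y)\;,\quad w(cy)=\rho(c)w(y)+\iota(y)
\end{equation}
for all $y\in O$. Since $\F_3$ is free and acts freely, a solution is determined by an arbitrary choice of its value at one point of each $\F_3$-orbit. The fiber is therefore a coset of the compact group $\cK_O$ of solutions of the homogeneous equations, and $\cK_O$ is a product of copies of $\T^2$ indexed by the $\F_3$-orbits in $O$. We give this coset the Haar measure. For $v$ we take a non-trivial character of $w(x)$.

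To prove mixing, it is enough to consider two functions $f,f'$ of the form
$$(x,w)\mapsto\prod_{\psi\in\Psi}\chi_\psi(w(\psi x))\;,$$
where $\Psi\subset[\cR_X]$ is finite and the $\chi_\psi$ are characters of $\T^2$. Under translation by $\cK_{[x]}$, the function $f(x,\cdot)$ transforms by a character $f_x$ of $\cK_{[x]}$. So $\cov_{f,f'}(x,y)=0$ unless $f_x\neq1$ and $f_xf'_y=1$. Choose a finite set $F\subset\F_3$ and a set $U_0\subset X$ of measure close to $1$ such that, for $x\in U_0$, any two points of $\Psi x$ in the same $\F_3$-orbit differ by an element of $F$. There is then a finite set $I\subset\Z^2$ such that, for $x\in U_0$, the components of $f_x$ and $f'_x$ at the orbit of $\psi x$ have the form $w\mapsto\chi(w(\psi x))$ with $\chi\in I$.

Suppose that $x,y\in U_0$ and $\cov_{f,f'}(x,y)\neq0$. An orbit at which $f_x$ is non-trivial contains points $\psi x$ and $\psi'y=u\psi x$, with $\psi,\psi'\in\Psi$ and $u\in\F_3$. Moreover $\chi'\circ\rho(u)=\chi^{-1}$ for some non-trivial $\chi,\chi'\in I$. This leaves finitely many possibilities for $u$, independently of $x$ and $y$. So the extension is mixing, and in particular ergodic.

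The map $(x,w)\mapsto w(x)$ is measure preserving from $X^\sharp$ to $\T^2$ and equivariant for $\langle a,b\rangle$. Let $A_0\subset\rL^\infty(X^\sharp)$ be the algebra of functions of $w(x)$. Together with the unitaries $u_a$ and $u_b$, it generates a copy of $\rL^\infty(\T^2)\rtimes\F_2$. Hence $A_0\subset\rL(\cR_{X^\sharp})$ is rigid. The same is true for $u_c^*A_0u_c$, which is the algebra of functions of $w(cx)$, and hence for $A_0\vee u_c^*A_0u_c$. The last algebra contains $\rL^\infty(X)$, because $\iota(x)=w(cx)-\rho(c)w(x)$.
\end{proof}

For the rest of this section, $\pi:X'\to X$ is any extension of II$_1$ spaces such that $\rL^\infty(X)\subset\rL(\cR_{X'})$ is rigid. The next lemma adapts Step 1 in the proof of \cite[Theorem 4.1]{PV-F}.

\begin{lemma}\label{lem.close}
For $i\in\N$, let $q_i,q_i'$ be $X'$-charts on a II$_\infty$ space $Y_i$. Assume that $\inf_i\eta(U_{q_i})>0$ and that $\|\beta_{q_i}(x)-\beta_{q_i'}(x)\|_2\to0$ for all $x\in\rL(\cR_{X'})$. Then $\pi q_i\approx\pi q'_i$ for all large $i$.
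\end{lemma}
\begin{proof}
Let $\rL(\cR_{X'})$ act on $\rL^2(\cR_{Y_i}\cap(U_{q_i}\times U_{q'_i}))$ through $\beta_{q_i}$ on the left and $\beta_{q'_i}$ on the right. The hypothesis for $x=1$ says that $\eta(U_{q_i}\triangle U_{q'_i})\to0$. So the projections $1_{U_{q_i}\cap U_{q'_i}}$, once normalized, are almost tracial and almost central unit vectors. For large $i$, there is therefore a non-zero $\rL^\infty(X)$-central vector. It is supported on the pairs $y\sim y'$ with $\pi q_i(y)=\pi q_i'(y')$. Now apply \eqref{eq.dichotomy}.
\end{proof}

\begin{lemma}\label{lem.charts}
Let $Y$ be a II$_\infty$ space.
\begin{enumerate}
\item As $q$ runs through the $X'$-charts on $Y$, the charts $\pi q$ fall into countably many equivalence classes.
\item Suppose that $Y$ is the inverse limit of extensions $Y_0\leftarrow Y_1\leftarrow\cdots$ and that every $Y\times_{Y_n}Y$ is ergodic. For every $X'$-chart $q$ on $Y$, the chart $\pi q$ is equivalent to the lift of an $X$-chart on some $Y_n$.
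\end{enumerate}
\end{lemma}
\begin{proof}
1. The embeddings $\beta_q$ form a separable metrizable space under pointwise $\|\cdot\|_2$-convergence. An uncountable family of charts therefore contains a chart $q$ and a sequence $q_i\neq q$ with $\beta_{q_i}\to\beta_q$. By Lemma \ref{lem.close}, $\pi q_i\approx\pi q$ for large $i$.

2. Composing $q$ with the two coordinate maps gives charts $q_n,q'_n$ on $Y\times_{Y_n}Y$. If $E_n$ denotes the conditional expectation of $\rL(\cR_Y)$ onto $\rL(\cR_{Y_n})$, then
$$\|\beta_{q_n}(x)-\beta_{q'_n}(x)\|_2\leq2\|\beta_q(x)-E_n(\beta_q(x))\|_2\to0\;.$$
Fix $n$ with $\pi q_n\approx\pi q'_n$. This means that $\overline{\pi q}$ is almost surely constant on the fiber over $y\in Y_n$. Call its value $O(y)$; it depends only on the class of $y$.

For $y\in Y_n$ and $x\in X$, let $m(y,x)$ be the conditional probability that a point over $y$ lies in $U_q$ and is sent to $x$ by $\pi q$. The sum $\sum_{y'\sim y}m(y',x)$ equals $1$ if $x\in O(y)$ and $0$ otherwise. Fix a Borel linear order on $Y_n$. Consider the pairs $(y,x)$ such that $x\in O(y)$ and $y$ is the first among the finitely many points of its class at which $m(\cdot,x)$ is maximal. By the Lusin--Novikov theorem, the set of these pairs is a disjoint union of graphs of maps $f_i:D_i\to X$, with $D_i\subset Y_n$ and $i\in\N$. Since $Y_n$ is a II$_\infty$ space, there are everywhere defined $\vphi_i\in[[\cR_{Y_n}]]$ with disjoint ranges. Define $q'$ on $U'=\bigcup_i\vphi_i(D_i)$ by $q'(\vphi_iy)=f_i(y)$. Then $q'$ maps $[y]\cap U'$ bijectively onto $O(y)$. So its lift to $Y$ is the composition of $\pi q$ with an element of $[[\cR_Y]]$ with range $U_q$. It follows that $q'$ is a chart whose lift is equivalent to $\pi q$.
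\end{proof}

\section{Extensions with no unwanted symmetries}\label{sec.nosym}

For an extension $Z\to X$ of II$_1$ spaces, let $\Aut(Z/X)$ be the group of automorphisms of $\cR_{Z^\infty}$ that cover the identity map of $X^\infty$. Its elements preserve the measure and commute with the lift of every element of $[[\cR_{X^\infty}]]$. The following is the main technical result of the paper. For the conjecture of Popa and Vaes, one only needs the case $G=\{e\}$ and $Z_0=X_0$, where it produces a relation whose amplification has no outer automorphisms.

\begin{theorem}\label{thm.tower}
Let $Z_0\to X_0$ be a $G$-extension of II$_1$ spaces. Assume that $[\cR_{X_0}]$ contains a freely acting copy of $\F_3$ and that $G\to\Out(\cR_{X_0^\infty})$ is injective. Let $\cT_0$ be a countable family of local groups on $Z_0^\infty$. There are $G$-extensions $X_0\leftarrow X_1\leftarrow\cdots$ such that the spaces
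$$Z_n=X_n\times_{X_0}Z_0\;,\qquad X=\varprojlim X_n\;,\qquad Z=\varprojlim Z_n$$
have the following properties.
\begin{enumerate}
\item $Z$ is ergodic and each $X_{n+1}\to X_n$ factors through $X_n^\sharp$.
\item $Z^\infty\to Z_0^\infty$ is $T$-ergodic for every $T\in\cT_0$.
\item $\Out(\cR_{Z^\infty})=\Aut(Z/X)\rtimes G$.
\end{enumerate}
\end{theorem}

To exclude a candidate for a symmetry, we will give new invariant functions to a hyperfinite subrelation, but not to its image under the candidate. The subrelation is provided by the next lemma, whose inductive part is in the spirit of Popa's construction of singular maximal abelian subalgebras \cite{P-sing}.

Let $H=\bigoplus_{j\in\N}\Z/2\Z$, with generators $h_j$. For $E\subset\N$, put $H_E=\langle h_j\mid j\in E\rangle$. If $H$ acts freely on $X$ inside $[\cR_X]$ and $q$ is an $X$-chart, then $H_E^q$ denotes the lifted action on $U_q$ and $\cS^q_E$ denotes its orbit relation.

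\begin{lemma}\label{lem.generic}
Let $X$ be a II$_1$ space and $Y$ a II$_\infty$ space. Let $\cP$ and $\cQ$ be countable sets of $X$-charts on $Y$ with $p\not\approx q$ for all $p\in\cP$ and $q\in\cQ$. Let $\cT$ be a countable family of local groups on $Y$. There are a free action of $H$ inside $[\cR_X]$ and an infinite set $E\subset\N$ with infinite complement such that the following holds.
\begin{enumerate}
\item For every $p\in\cP$, all $T\in\cT$ and all $H^q_E$, $q\in\cQ$, escape $\cS_E^p$.
\item If $q\in\cQ$ and $f\in\rL^2(U_q)$ is $H_E^q$-invariant, then $\|f\circ h_j^q-f\|_2\to0$ as $j\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a countable group $\Sigma\subset[\cR_Y]$ generating $\cR_Y$.

{\bf Step 1.} {\it There is a free action of $H$ inside $[\cR_X]$ such that}
\begin{equation}\label{eq.step1}
\lim_{j\to\infty}\eta\bigl(\{y\in U_q\mid\psi'y\in U_p\;,\;\psi\,h_j^q\,y=(h_jh)^p\,\psi'y\}\bigr)=0
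\end{equation}
{\it for all $p\in\cP$, $q\in\cQ$, $\psi,\psi'\in\Sigma$ and $h\in H$.}

Enumerate the quadruples $(p,q,\psi,\psi')$. Suppose that $H_{<j}=\langle h_1,\ldots,h_{j-1}\rangle$ already acts freely. We define $h_j$ so that the measure in \eqref{eq.step1} is less than $1/j$ for the first $j$ quadruples and all $h\in H_{<j}$.

Let $D=(\Z/2\Z)^L$. Cut a fundamental domain of $H_{<j}$ into $2^L$ pieces of equal measure and identify them by elements of $[[\cR_X]]$. This extends the given action to a free action of $H_{<j}\times D$ inside $[\cR_X]$. Take a finite partition of $X$ into $(H_{<j}\times D)$-invariant sets. Let $\omega:X\to D\setminus\{e\}$ be the random function that is constant on each piece, with independent and uniformly distributed values. Put $h_jx=\omega(x)x$. Then $h_j$ is an involution that commutes with $H_{<j}$, and $\langle H_{<j},h_j\rangle$ acts freely. The equation in \eqref{eq.step1} becomes
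$$\psi\,\omega(qy)^q\,y=(\omega(p\psi'y)h)^p\,\psi'y\;.$$
Given $y$ and $\omega(qy)$, at most one value of $\omega(p\psi'y)$ solves it. So it holds with probability at most $(2^L-1)^{-1}$ whenever $qy$ and $p\psi'y$ lie in different pieces. By \eqref{eq.dichotomy}, these two points are inequivalent for almost every $y$. Let the partition run through a refining sequence that separates the orbits of the finite group $H_{<j}\times D$. The limit superior of the expected measure of the set in \eqref{eq.step1} is then at most $(2^L-1)^{-1}\eta(U_q)$. There are only finitely many sets to consider. So if we first take $L$ large and then the partition fine enough, some $\omega$ makes the sum of their measures less than $1/j$.

We fix this action. In the remaining steps, we show that a comeager set of $E\in\{0,1\}^\N$ satisfies 1 and 2. This suffices, since the sets that are finite or cofinite form a countable family.

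{\bf Step 2.} {\it Property 1 is generic.}
Fix $p\in\cP$, a finite set $\Psi\subset\Sigma$, $\eps>0$ and a local group $T$ acting on $U\subset Y$. For $t\in T$, $h\in H$ and $E\subset\N$, put
$$a(t,h)=\sum_{\psi,\psi'\in\Psi}\eta\bigl(\{y\in U\mid\psi'y\in U_p\;,\;\psi ty=h^p\psi'y\}\bigr)\;,\qquad d(t,E)=\sum_{h\in H_E}a(t,h)\;.$$
The set of $y\in U$ with $(ty,y)\in\cS^p_E[\Psi]$ has measure at most $d(t,E)$. By freeness, both $\sum_ha(t,h)$ and $\sum_ta(t,h)$ are at most $|\Psi|^2\eta(U)$. The first bound shows that $d(t,E)$ is continuous in $E$. The second shows that $d(t,E_0)\to0$ as $t\to\infty$, for every finite set $E_0$. Hence
$$\{E\mid d(t,E)<\eps\;\text{for some}\;t\in T\}$$
is open and contains all finite sets. So it is dense. This deals with $T\in\cT$.

Next take $T=H^q$ with $q\in\cQ$. The set
$$\{E\mid d(h_j^q,E)<\eps\;\text{for some}\;j\in E\}$$
is open. If $E_0$ is finite and $j\notin E_0$, then
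$$d(h_j^q,E_0\cup\{j\})=d(h_j^q,E_0)+\sum_{h\in H_{E_0}}a(h_j^q,h_jh)\;,$$
which tends to $0$ by \eqref{eq.step1}. Since $E_0\cup\{j\}\to E_0$, this open set is dense as well. Intersecting countably many sets of these two kinds gives property 1.

{\bf Step 3.} {\it Property 2 is generic.}
Fix $q\in\cQ$. Let $\cK\subset\rL^2(U_q)$ be the closure of the space of vectors fixed by all but finitely many $h_j^q$. Every $f\in\cK$ satisfies $\|f\circ h_j^q-f\|_2\to0$. Let $f\in\cK^\perp$ and $\eps>0$. Consider the set of $E$ such that, for some finite $E_0\subset E$, the average of $f$ over $H^q_{E_0}$ has norm less than $\eps$. This set is open. It contains every cofinite $E$, because the averages converge to the projection of $f$ onto the $H_E^q$-invariant vectors. So it is dense. Letting $f$ run through a countable dense subset of $\cK^\perp$, we find that for generic $E$ all $H_E^q$-invariant vectors lie in $\cK$.
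\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tower}]
Add to $\cT_0$ the group $T_*$ generated by an ergodic element of $[\cR_{Z_0}]$, acting on $Z_0\times\{0\}$. Choose integers $k(n)$ with $k(0)=0$ and $0\leq k(n)<n$ for $n\geq1$, such that every value is taken infinitely often. For $k\leq n$, denote by $p_k:Z_n\times\{0\}\to X_k$ the obvious chart on $Z_n^\infty$, and use the same symbol for its lift to $Z^\infty$.

{\bf Step 1.} {\it Construction of the tower.}
Suppose that $X_0,\ldots,X_n$ have been defined, that $T_*$ is ergodic on $Z_n$ and that we have a countable family $\cT_n$ of local groups on $Z_n^\infty$. Put $k=k(n)$ and $\cP_n=\{p_k\theta_g\mid g\in G\}$. If $n=0$, put $\cQ_n=\emptyset$. Otherwise, consider the $X_k$-charts on $Z_n^\infty$ that factor through an $X_{k+1}$-chart and are not equivalent to an element of $\cP_n$. Let $\cQ_n$ contain one of them from each equivalence class. Since $X_{k+1}$ extends $X_k^\sharp$, the set $\cQ_n$ is countable by Lemma \ref{lem.charts}.

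Apply Lemma \ref{lem.generic} to $\cP_n$, $\cQ_n$ and $\cT_n$. We obtain an action of $H$ on $X_k$ and a set $E$, both depending on $n$. Let $X_k^E\to X_k$ be the extension whose fiber over a class $O$ is $\{\pm1\}^{H_E\backslash O}$, with the uniform product measure. Functions of the signs of disjoint sets of orbits are independent, so this extension is mixing relative to the orbit relation of $H_E$. Define
$$X_{n+1}=\Coind\bigl(X_n^\sharp\times_{X_k}X_k^E\bigr)\;,\qquad\cT_{n+1}=\cT_n\cup\{H_E^q\mid q\in\cQ_n\}\;,$$
where the co-induction is taken over $X_n$ and the local groups are lifted to $Z_{n+1}^\infty$.

The extension $Z_{n+1}^\infty\to Z_n^\infty$ is a countable fiber product. Each of its factors is mixing, or mixing relative to $\cS_E^p$ for some $p\in\cP_n$. By Lemma \ref{lem.Terg}, this extension and its base changes are $T$-ergodic for all $T\in\cT_{n+1}$. In particular $T_*$ is ergodic on $Z_{n+1}$, and the induction continues. Since the families $\cT_n$ increase, we conclude that
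\begin{equation}\label{eq.Terg}
\text{$Z^\infty\to Z_n^\infty$ and its base changes are $T$-ergodic for all $T\in\cT_{n+1}$.}
\end{equation}
Taking $T=T_*$ shows that $Z$ and all $Z\times_{Z_n}Z$ are ergodic. We have proved properties 1 and 2.

{\bf Step 2.} {\it For every $\Delta\in\Aut(\cR_{Z^\infty})$ and every $k$, there is $g_k\in G$ with $p_k\Delta\approx p_k\theta_{g_k}$.}

Suppose that this fails for $k$. Apply the second part of Lemma \ref{lem.charts} to the extension $X_{k+2}\to X_{k+1}$ and the chart $p_{k+2}\Delta$. It shows that, for all large $n$, the chart $p_{k+1}\Delta$ is equivalent to the lift of a chart on $Z_n^\infty$. Choose such an $n\geq1$ with $k(n)=k$. Then $p_k\Delta$ is equivalent to the lift of some $q\in\cQ_n$. In a II$_\infty$ space, an element of the full pseudogroup with domain of finite measure extends to an element of the full group. So after multiplying $\Delta$ on the right by an element of $[\cR_{Z^\infty}]$, we may assume that $p_k\Delta=q$.

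Let $H\actson X_k$ and $E$ be the objects chosen at stage $n$. We have $\Delta\circ h^q=h^{p_k}\circ\Delta$ for all $h\in H$. Let $\xi:X_k^E\to\{\pm1\}$ assign to a point over $x$ the sign of the orbit $H_Ex$. We view $\xi$ as a function on $Z\times\{0\}$, through $Z\to X_{n+1}\to X_k^E$. It is invariant under $H_E^{p_k}$, and it is orthogonal to $\xi\circ h_j^{p_k}$ for every $j\notin E$. Hence the non-zero function $f=\xi\circ\Delta$ is $H_E^q$-invariant and orthogonal to $f\circ h_j^q$ for infinitely many $j$. By \eqref{eq.Terg}, $f$ comes from a function on $U_q\subset Z_n^\infty$. This contradicts property 2 in Lemma \ref{lem.generic}.

{\bf Step 3.} {\it Proof of property 3.}
Composing with $X_k\to X_0$ gives $p_0\theta_{g_k}\approx p_0\theta_{g_0}$. So $\theta_{g_k}$ and $\theta_{g_0}$ define the same element of $\Out(\cR_{X_0^\infty})$, and $g_k=g_0$ for all $k$. Replace $\Delta$ by $\Delta\theta_{g_0}^{-1}$. Writing $\pi_k:Z^\infty\to X_k^\infty$ for the extension maps, we then have $\pi_k(\Delta z)\sim\pi_k(z)$ for all $k$ and almost all $z$.

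The maps $\pi_0$ and $\pi_0\Delta$ send $[z]$ bijectively onto the same class. So there is $\vphi\in[\cR_{Z^\infty}]$ with $\pi_0\vphi=\pi_0\Delta$. The points $\pi_k(\vphi z)$ and $\pi_k(\Delta z)$ are equivalent and lie over the same point of $X_0^\infty$. Hence they are equal, for every $k$. This means that $\Delta\vphi^{-1}\in\Aut(Z/X)$.

So $\Aut(Z/X)$ and $G$ generate $\Out(\cR_{Z^\infty})$, and the $\theta_g$ clearly normalize $\Aut(Z/X)$. Finally, suppose that $\alpha\theta_g$ is inner for some $\alpha\in\Aut(Z/X)$. Then $\theta_g$ is inner on $X_0^\infty$, so that $g=e$. Now $\alpha z$ and $z$ are equivalent and lie over the same point of $X^\infty$, so that $\alpha=\id$.
\end{proof}

\section{Extensions with prescribed symmetries}\label{sec.prescribed}

It remains to choose $Z_0\to X_0$ in such a way that $\Aut(Z/X)$ can be computed. As in \cite{PV-Bern}, we single out one coordinate of a product as the algebra of invariant functions of a subgroup. In our setting, this subgroup has to be manufactured inside a full group, and we do so with random matchings.

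We first present a centralizer group by means of involutions, using an observation from \cite{PV-emb} and \cite{V-lc}. Let $\cG$ be the centralizer of a countable group of p.m.p.\ transformations $\gamma$ of a probability space $K_0$. On $K=K_0^\N$, consider the transpositions of coordinates and the involutions
$$(k_1,k_2,k_3,\ldots)\mapsto(\gamma k_2,\gamma^{-1}k_1,k_3,\ldots)\;.$$
By the Hewitt--Savage law, the functions invariant under all finitary permutations fixing $i$ are the functions of $k_i$. So an automorphism of $K$ commuting with the transpositions has the form $\alpha^\N$. It commutes with the other involutions if and only if $\alpha\in\cG$. We may therefore assume that $\cG$ is the centralizer of a sequence $(\lambda_j)_{j\in\N}$ of p.m.p.\ transformations of $K$ with $\lambda_j^2=\id$, and that the set $J=\{j\mid\lambda_j=\id\}$ is infinite.

\begin{proposition}\label{prop.matching}
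Let $\Omega$ be a II$_1$ space with $\cR_\Omega$ non-amenable. There are extensions $W\to V\to\Omega$, involutions $t_j\in[\cR_V]$ and a measure preserving map $\zeta:W\to K$ with the following properties.
\begin{enumerate}
\item $W\to\Omega$ is a composition of two mixing extensions. The fibers of $V\to\Omega$ are non-atomic, and $[\cR_V]$ contains a freely acting copy of $\F_3$.
\item $\zeta\circ t_j=\lambda_j\circ\zeta$ for all $j$. The algebra $\rL^\infty(W)$ is generated by $\rL^\infty(V)$ and the functions of $\zeta\circ\psi$, $\psi\in[\cR_V]$.
\item $\cG$ acts continuously by automorphisms of $\cR_W$ that cover the identity of $V$, with $\zeta\circ\alpha=\alpha\circ\zeta$ for $\alpha\in\cG$.
\item $T=\langle t_j\mid j\in J\rangle$ is a local group, and the $T$-invariant functions on $W$ are exactly the functions of $\zeta$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1.} {\it The construction.}
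Let $B\to\Omega$ be the Bernoulli extension and take $\F_2=\langle a,b\rangle\subset[\cR_B]$ as in Theorem \ref{thm.GL}. The transformations $a_j=b^jab^{-j}$ are ergodic and freely generate a free action. By Dye's theorem \cite{dye}, the orbits of $a_j$ are those of a free ergodic action of $H$. Take for $\Lambda_j$ a large finite subgroup of this copy of $H$. We can arrange that $n_j=|\Lambda_j|\geq2^{j+2}$ and that
\begin{equation}\label{eq.average}
\frac1{n_j}\sum_{c\in\Lambda_j}f\circ c\to\int f\quad\text{in $\rL^2(B)$, for every $f\in\rL^2(B)$.}
\end{equation}
The free product $\Lambda=\Lambda_1*\Lambda_2*\cdots$ acts freely on $B$.

The fiber of $V$ over a class $O\subset B$ is obtained by choosing, independently for every $j$ and every $\Lambda_j$-orbit in $O$, a uniformly distributed perfect matching of that orbit. Let $m$ denote the family of these matchings, and $m_j(y)$ the partner of $y$ in $\Lambda_jy$. Put $t_j(x,m)=(m_j(x),m)$. The $t_j$ generate a free action of a free product of copies of $\Z/2\Z$, so $T$ is a local group. The edges $\{y,m_j(y)\}$ form a forest on $O$, whose components we call \emph{clusters}.

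The fiber of $W$ over $(O,m)$ consists of the maps $z:O\to K$ with $z(m_j(y))=\lambda_jz(y)$ for all $y$ and $j$. Such a map is determined by its value at one point of each cluster. We choose these values independently, according to the measure of $K$; the resulting law does not depend on the chosen points. Put $\zeta(x,m,z)=z(x)$ and $\alpha(x,m,z)=(x,m,\alpha\circ z)$ for $\alpha\in\cG$. Properties 2 and 3 are clear, and so is the second sentence of property 1.

For a reduced word $u=c_l\cdots c_1\in\Lambda$ with $c_i\in\Lambda_{j_i}$, put $\phi(u)=\prod_i(n_{j_i}-3)^{-1}$. Then $\phi(u)\to0$ as $u\to\infty$ in $\Lambda$. The points $y$ and $uy$ belong to the same cluster if and only if each step of the path $y,c_1y,\ldots,uy$ is an edge. These $l$ steps concern $l$ different matchings. So this event has probability at most $\phi(u)$.

{\bf Step 2.} {\it The extension $W\to B$ is mixing.}
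Fix a finite set $\Psi\subset[\cR_B]$ and $N\in\N$. Call a bounded function on $V$ \emph{local} if it depends only on $x$ and on the matchings of the orbits $\Lambda_i\psi x$ with $i\leq N$ and $\psi\in\Psi$. As $\Psi$ and $N$ vary, these functions are dense in $\rL^2(V)$. For local $f,f'$, we have
\begin{equation}\label{eq.local}
\cov_{f,f'}(y,x)=0\quad\text{unless}\;\;\psi y\in\Lambda_i\psi'x\;\;\text{for some}\;\;i\leq N\;\text{and}\;\psi,\psi'\in\Psi\;.
\end{equation}
So $V\to B$ is mixing.

Now let $f,f'$ be bounded functions on $W$ that depend only on $(x,m)$ and on the values $z(\psi x)$, $\psi\in\Psi$. Given $m$, the variables $f(y,m,\cdot)$ and $f'(x,m,\cdot)$ are independent unless a cluster meets both $\Psi y$ and $\Psi x$. So, for covariances over $B$,
$$|\cov_{f,f'}(y,x)-\cov_{\bE_Vf,\bE_Vf'}(y,x)|\leq2\|f\|_\infty\|f'\|_\infty\sum\phi(u)\;,$$
where the sum runs over the triples $(\psi,\psi',u)\in\Psi\times\Psi\times\Lambda$ with $\psi y=u\psi'x$. There are at most $|\Psi|^2$ terms. As $\phi$ vanishes at infinity, $W\to B$ is mixing. This proves property 1.

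{\bf Step 3.} {\it For all $f,f'\in\rL^2(V)$, we have $\int(f\circ t_j)f'\to\int f\int f'$.}
We may assume that $f,f'$ are local and that $j>N$. Then $m_j(x)=cx$, where $c$ is uniformly distributed in $\Lambda_j\setminus\{e\}$ and independent of the matchings on which $f$ and $f'$ depend. Hence
$$\int(f\circ t_j)f'=\frac1{n_j-1}\sum_{c\in\Lambda_j\setminus\{e\}}\int_B\bigl((\bE_Bf)(cx)(\bE_Bf')(x)+\cov_{f,f'}(cx,x)\bigr)\,d\eta(x)\;.$$
By \eqref{eq.local}, for each $x$ at most $|\Psi|^2(n_1+\cdots+n_N)$ of the covariances are non-zero. Now apply \eqref{eq.average}.

{\bf Step 4.} {\it Proof of property 4.}
Let $\delta_j$ be the probability that some cluster other than that of $x$ meets both $\Psi x$ and $\Psi m_j(x)$. We claim that $\delta_j\to0$. Fix $x$ and $\psi,\psi'\in\Psi$, and condition on $m_j(x)=cx$. The points $\psi'x$ and $\psi cx$ can only lie in the same cluster if $\psi cx=u\psi'x$ for some $u\in\Lambda$. If this cluster does not contain $x$, the path defined by $u$ avoids $x$ and $cx$. After the conditioning, the matchings are still independent, and the matching of $\Lambda_jx$ is uniform on the remaining $n_j-2$ points. So the path consists of edges with conditional probability at most $\phi(u)$. Different $c$ give different $u$. The average of these bounds over $c\in\Lambda_j\setminus\{e\}$ therefore tends to $0$, uniformly in $x$. This proves the claim.

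Let $f,f'$ be functions on $W$ as in Step 2. The map $\zeta$ is independent of $V$, so $V\times K$ is a quotient of the measure space $W$. Let $\hat f,\hat f'$ be the conditional expectations onto it. Take $j\in J$. Outside the event of probability $\delta_j$, the functions $f\circ t_j$ and $f'$ are conditionally independent given $(x,m,z(x))$, with conditional expectations $\hat f\circ(t_j\times\id)$ and $\hat f'$. So
$$\Bigl|\int_W(f\circ t_j)f'-\int_{V\times K}(\hat f\circ(t_j\times\id))\,\hat f'\Bigr|\leq2\delta_j\|f\|_\infty\|f'\|_\infty\;.$$
By Step 3, as $j\to\infty$ in $J$, the operators $f\mapsto f\circ t_j$ on $\rL^2(W)$ converge weakly to the conditional expectation onto the functions of $\zeta$. Property 4 follows.
\end{proof}

\begin{theorem}\label{thm.prescribed}
Let $\Omega$ be a II$_1$ space with a $G$-structure and with $\cR_\Omega$ non-amenable. Let $\cG$ be a centralizer group. There are $G$-extensions $Z_0\to X_0\to\Omega$ and a family $\cT_0$ for which Theorem \ref{thm.tower} produces a space $Z$ with
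$$\Out(\cR_{Z^\infty})\cong\cG^G\rtimes G\;.$$
The elements of $\cG^G$ preserve the measure, and the elements of $G$ scale it as they do on $\Omega^\infty$.
\end{theorem}
\begin{proof}
Take $W\to V\to\Omega$ from Proposition \ref{prop.matching} and put $Z_0=\Coind W$ and $X_0=\Coind V$. These spaces are ergodic by Lemma \ref{lem.Terg}, and $[\cR_{X_0}]$ contains a freely acting copy of $\F_3$. If $\theta_g$ is inner on $X_0^\infty$, the coordinates $\kappa_g$ and $\kappa_e$ agree almost everywhere. Distinct coordinates are conditionally independent and non-atomic, so $g=e$.

For $s\in G$, the coordinate $\kappa_s$ defines a $W$-chart $r_s$ on $Z_0^\infty$ that lifts the chart $p\theta_s$ on $\Omega^\infty$. Put $\zeta_s=\zeta\circ r_s$, and let $T_s$ be the lift of $T$ along $r_s$. The space $Z_0^\infty$ is obtained from $(p\theta_s)^*W$ by a sequence of mixing extensions. By Lemma \ref{lem.Terg}, its $T_s$-invariant functions are the functions of $\zeta_s$. Apply Theorem \ref{thm.tower} with $\cT_0=\{T_s\mid s\in G\}$. Then the same description of the $T_s$-invariant functions holds on $Z^\infty$.

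Acting on each coordinate $\kappa_s$ separately, $\cG^G$ embeds in $\Aut(Z/X)$, and the $\theta_g$ normalize it by permuting the coordinates. Conversely, let $\Delta\in\Aut(Z/X)$. Since $t_j\in[\cR_V]$, each $t_j^{r_s}$ is the lift of an element of $[[\cR_{X_0^\infty}]]$, and so commutes with $\Delta$. In particular, $\Delta$ preserves the algebra of $T_s$-invariant functions. So $\zeta_s\circ\Delta=\alpha_s\circ\zeta_s$ for a p.m.p.\ automorphism $\alpha_s$ of $K$. From $\zeta_s\circ t_j^{r_s}=\lambda_j\circ\zeta_s$, we get that $\alpha_s$ commutes with all $\lambda_j$, i.e.\ $\alpha_s\in\cG$. The automorphisms $\Delta$ and $(\alpha_s)_{s\in G}$ agree on $\rL^\infty(X^\infty)$, on the functions of the $\zeta_s$, and on the translates of these functions by $[[\cR_{X^\infty}]]$. Together these generate $\rL^\infty(Z^\infty)$. Hence $\Aut(Z/X)=\cG^G$.
\end{proof}

\section{Passing to the II$_1$ factors}\label{sec.factor}

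We use Popa's intertwining theorem \cite[Theorem 2.1 and Corollary 2.3]{P-strong1} in the following form. Let $A\subset M$ and $P\subset rMr$ be von Neumann subalgebras, where $M$ is a II$_1$ factor with separable predual and $r$ is a projection. Either a corner of $P$ embeds into $A$ inside $M$, written $P\prec A$, or there are unitaries $w_i\in P$ such that
\begin{equation}\label{eq.noembed}
\|E_A(xw_iy)\|_2\to0\quad\text{for all}\;\;x,y\in M\;.
\end{equation}
Suppose that $A\subset M$ and $P'\cap rMr\subset rMr$ are Cartan subalgebras, that $r\in A$ and that $P\prec A$. Then $A\prec P'\cap rMr$ by \cite[Lemma 3.5]{V-bim}. By \cite[Theorem A.1]{P-Betti}, it follows that $P'\cap rMr$ and $Ar$ are unitarily conjugate in $rMr$.

\begin{theorem}\label{thm.cartan}
Let $Z$ and $Z'$ be spaces produced by Theorem \ref{thm.tower}, possibly from different data. Put $M=\rL(\cR_Z)$ and $A=\rL^\infty(Z)$. If $r\in A$ is a non-zero projection and $\Theta:\rL(\cR_{Z'})\to rMr$ is an isomorphism, then $\Theta(\rL^\infty(Z'))$ is unitarily conjugate to $Ar$.
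\end{theorem}
\begin{proof}
Conjugating by an element of $[\cR_Z]$, we may assume that $r\in\rL^\infty(Z_0)$. Put $M_n=\rL(\cR_{Z_n})$ and $A_n=\rL^\infty(Z_n)$, and let $E_n:M\to M_n$ be the conditional expectation. Because $Z\to Z_n$ is injective on classes, $A_n'\cap M=A$. By ergodicity, $M_n'\cap M=\C1$.

Let $X_0'$ be the bottom space of the tower of $Z'$ and put $P=\Theta(\rL^\infty(X'_0))$. The inclusion $P\subset rMr$ is rigid by Proposition \ref{prop.sharp}. As above, $P'\cap rMr=\Theta(\rL^\infty(Z'))$. Moreover $P$ is regular in $rMr$, since $\rL^\infty(X_0')$ is normalized by the unitaries of $\rL^\infty(Z')$ and by the lifts of $[\cR_{X_0'}]$. It suffices to prove that $P\prec A$. Assume instead that we have unitaries $w_i\in P$ satisfying \eqref{eq.noembed}.

{\bf Step 1.} {\it For some $n$, the projections of finite trace in $P'\cap r\langle M,e_n\rangle r$ have supremum $r$.}

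Here $\langle M,e_n\rangle$ is the basic construction of $M_n\subset M$, with its trace $\Tr$. For $x\in M$, we have $\|xe_n-e_nx\|_{2,\Tr}^2=2\|x-E_n(x)\|_2^2\to0$. So the unit vectors $\tau(r)^{-1/2}re_n$ in the $rMr$-bimodules $r\rL^2(\langle M,e_n\rangle)r$ are tracial and almost central. By rigidity, one of these bimodules contains a non-zero $P$-central vector. Fix this $n$ and write $\cM=\langle M,e_n\rangle$. A spectral projection of the absolute value of this vector is a non-zero projection of finite trace in $P'\cap r\cM r$. The supremum of all such projections commutes with the normalizer of $P$. So it belongs to $(rMr)'\cap r\cM r=(M'\cap\cM)r$. This algebra is $\C r$, because $M'\cap\cM$ is anti-isomorphic to $M_n'\cap M$.

From now on, let $v\in\rL^\infty(X_n^\sharp)\subset A$ be the unitary of Proposition \ref{prop.sharp}. It lives on the intermediate extension $Z_n\times_{X_n}X_n^\sharp$ of $Z\to Z_n$, which is mixing over $Z_n$, and $E_n(v)=0$.

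{\bf Step 2.} {\it For all $x,y\in M$, we have $\|E_n(x\,E_n(yw_i)\,v)\|_2\to0$.}

Put $b_i=E_n(yw_i)$ and view it as a square integrable function on $\cR_{Z_n}$. For $\psi\in[\cR_{Z_n}]$, we have $\|E_{A_n}(b_iu_\psi)\|_2\leq\|E_A(yw_iu_\psi)\|_2\to0$. So $b_i\to0$ in $\rL^2$ on the graph of every element of $[\cR_{Z_n}]$. The elements $u_\psi a$, with $\psi\in[\cR_{Z_n}]$ and $a\in A$, span a $\|\cdot\|_2$-dense subspace of $M$. So we may assume that $x=a\in A$. Taking a conditional expectation, we may also assume that $a$ lives on $Z_n\times_{X_n}X_n^\sharp$. As functions on $\cR_{Z_n}$,
$$E_n(ab_iv)=b_i\cdot\cov_{a,v}\;.$$
Given $\eps>0$, take $U_0\subset Z_n$ and $\Psi$ as in Definition \ref{def.mixing}. On $\cR_{Z_n}|_{U_0}$, we have $|\cov_{a,v}|\leq\eps$ outside finitely many graphs. The integral of $|b_i|^2$ over the complement of $\cR_{Z_n}|_{U_0}$ is at most $2\eps\|y\|^2$. Therefore
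$$\limsup_i\|E_n(ab_iv)\|_2^2\leq(\eps^2+2\eps\|a\|^2)\|y\|^2\;.$$

{\bf Step 3.} {\it The contradiction.}
For $S,S'\in\cM$, acting on $\rL^2(M)$, put
$$c_i(S,S')=\langle S(w_i)\,v\,,\,S'(w_iv)\rangle\;.$$
If $S=xe_ny$ and $S'=x'e_ny'$ with $x,y,x',y'\in M$, Step 2 gives
$$c_i(S,S')=\langle E_n(x'^*x\,E_n(yw_i)\,v)\,,\,E_n(y'w_iv)\rangle\to0\;.$$
Such operators span a dense subspace of $\rL^2(\cM)$. For $w\in M$, we have $\|S(w)\|_2=\|Swe_n\|_{2,\Tr}\leq\|S\|_{2,\Tr}\|w\|$. Hence $c_i(S,S)\to0$ for every projection $S\in\cM$ of finite trace.

The projections in Step 1 form an upward directed set. So one of them, say $S$, satisfies
$$\|S(r)-r\|_2\leq\tfrac14\|r\|_2\quad\text{and}\quad\|S(rv)-rv\|_2\leq\tfrac14\|r\|_2\;.$$
Since $S$ commutes with $w_i$, the same bounds hold for $\|S(w_i)-w_i\|_2$ and $\|S(w_iv)-w_iv\|_2$. As $\langle w_iv,w_iv\rangle=\tau(r)$, we get $|c_i(S,S)|\geq\tau(r)/2$ for all $i$. This is the required contradiction.
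\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Write $\cR=\cR_\Omega$, lift $\sigma$ to a $G$-structure on $\Omega$ and take $\widetilde\cR=\cR_Z$ from Theorem \ref{thm.prescribed}. This gives the statements on $\Out(\widetilde\cR^\infty)$ and $\cF(\widetilde\cR)$. By Theorem \ref{thm.cartan} and \cite{FM}, every $t\leq1$ in $\cF(M)$ belongs to $\cF(\widetilde\cR)$. So the two groups are equal.

The case $r=1$ of Theorem \ref{thm.cartan} shows that every automorphism of $M$ preserves $A$ after an inner perturbation. By \cite{FM}, the automorphisms preserving $A$ form the semidirect product of the group of $\T$-valued $1$-cocycles with $\Aut(\widetilde\cR)$. The inner ones among them form the semidirect product of the coboundaries with $[\widetilde\cR]$. Hence $\Out(M)\cong\bH^1(\widetilde\cR)\rtimes\Out(\widetilde\cR)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Let $\cR$ be given by a free ergodic p.m.p.\ action of $\Gamma$ and let $\cF\subset\cF(\cR)$ be a countable subgroup. The relation $\cR$ is non-amenable. Choose a homomorphism $\sigma:\F_\infty\to\Out(\cR^\infty)$ with $\module(\sigma(\F_\infty))=\cF$, and apply Theorem \ref{thm.C} with $\cG=\{1\}$. The action of $\Gamma$ lifts to a free ergodic p.m.p.\ action with orbit relation $\widetilde\cR$.
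\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
By Theorem \ref{thm.GL}, there is a free ergodic p.m.p.\ action $\Gamma\actson B$ to which Proposition \ref{prop.sharp} applies. As $\Gamma$ is not virtually abelian, it has a continuum of inequivalent infinite dimensional irreducible unitary representations $\rho_i$ (\cite{thoma}, \cite{glimm}). The Gaussian action $\Gamma\actson\Omega_i$ associated with $\rho_i$ is weakly mixing, and its Koopman representation contains $\rho_i$. Apply Theorem \ref{thm.prescribed}, with $G=\{e\}$, to the free ergodic action on $B^\sharp\times\Omega_i$. We get free ergodic actions $\Gamma\actson X_i$. By the proof of Theorem \ref{thm.C}, they have the required fundamental groups and outer automorphism groups.

For the topology on $\Out(\cR_i)$, view $\Aut(\cR_i)$ as a closed subgroup of $\Aut(M_i)$ and give $[\cR_i]$ the uniform topology. Multiplication $[\cR_i]\rtimes\cG\to\Aut(\cR_i)$ is a continuous bijective homomorphism of Polish groups, and hence a homeomorphism. So $\Out(\cR_i)\cong\cG$ as topological groups.

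Fix $i$. If $M_j$ is stably isomorphic to $M_i$, Theorem \ref{thm.cartan}, applied to the isomorphism or to its inverse, shows that $\cR_j^\infty\cong\cR_i^\infty$. Under this isomorphism, the map $X_j\to B^\sharp\to B$ becomes a $B$-chart $q_j$ on $X_i^\infty$ that factors through a $B^\sharp$-chart. The lift of $\Gamma\actson B$ along $q_j$ is conjugate to $\Gamma\actson X_j$, and equivalent charts give conjugate lifts. By Lemma \ref{lem.charts}, these actions $\Gamma\actson X_j$ fall into countably many conjugacy classes. A Koopman representation on a separable Hilbert space contains only countably many of the $\rho_j$. So only countably many $M_j$ are stably isomorphic to $M_i$, and a continuum of pairwise not stably isomorphic factors remains.
\end{proof}

\begin{remark}
If $\module\circ\,\sigma$ is injective and $\cG=\{1\}$, Theorem \ref{thm.C} gives $\Out(\widetilde\cR)=\{1\}$ together with the fundamental group $\module(\sigma(G))$. For example, let $\Gamma=\Gamma_0\times\Z$ with $\Gamma_0$ non-amenable, and let $\cF\subset\R_+$ be any countable subgroup. The hyperfinite II$_\infty$ relation is given by the translation action of the ring $\Q[\cF]$ on $\R$, and $\cF$ acts on it by multiplication. Starting from a product action of $\Gamma$, we therefore obtain a free ergodic p.m.p.\ action of $\Gamma$ with $\cF(M)=\cF(\cR)=\cF$ and $\Out(\cR)=\{1\}$.
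\end{remark}

\begin{thebibliography}{99}\setlength{\itemsep}{-1mm}\setlength{\parsep}{0mm}\small

\bibitem{BHI} {\sc L. Bowen, D. Hoff and A. Ioana}, von Neumann's problem and extensions of non-amenable equivalence relations. {\it Groups Geom. Dyn.} {\bf 12} (2018), 399--448.

\bibitem{burger} {\sc M. Burger}, Kazhdan constants for $\SL(3,\Z)$. {\it J. Reine Angew. Math.} {\bf 413} (1991), 36--67.

\bibitem{C-inj} {\sc A. Connes}, Classification of injective factors. {\it Ann. of Math.} {\bf 104} (1976), 73--115.

\bibitem{C-fund} {\sc A. Connes}, A factor of type II$_1$ with countable fundamental group. {\it J. Operator Theory} {\bf 4} (1980), 151--153.

\bibitem{deprez} {\sc S. Deprez}, Explicit examples of equivalence relations and II$_1$ factors with prescribed fundamental group and outer automorphism group. {\tt arXiv:1010.3612}

\bibitem{dye} {\sc H.A. Dye}, On groups of measure preserving transformations, I. {\it Amer. J. Math.} {\bf 81} (1959), 119--159.

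\bibitem{epstein} {\sc I. Epstein}, Orbit inequivalent actions of non-amenable groups. {\tt arXiv:0707.4215}

\bibitem{FM} {\sc J. Feldman and C.C. Moore}, Ergodic equivalence relations, cohomology, and von Neumann algebras, I, II. {\it Trans. Amer. Math. Soc.} {\bf 234} (1977), 289--324, 325--359.

\bibitem{furman} {\sc A. Furman}, Outer automorphism groups of some ergodic equivalence relations. {\it Comment. Math. Helv.} {\bf 80} (2005), 157--196.

\bibitem{gab} {\sc D. Gaboriau}, Free product actions with relative property (T) and trivial outer automorphism groups. {\it J. Funct. Anal.} {\bf 260} (2011), 414--427.

\bibitem{GL} {\sc D. Gaboriau and R. Lyons}, A measurable-group-theoretic solution to von Neumann's problem. {\it Invent. Math.} {\bf 177} (2009), 533--540.

\bibitem{GP} {\sc D. Gaboriau and S. Popa}, An uncountable family of nonorbit equivalent actions of $\F_n$. {\it J. Amer. Math. Soc.} {\bf 18} (2005), 547--559.

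\bibitem{gefter} {\sc S.L. Gefter}, Outer automorphism group of the ergodic equivalence relation generated by translations of dense subgroup of compact group on its homogeneous space. {\it Publ. Res. Inst. Math. Sci.} {\bf 32} (1996), 517--538.

\bibitem{glimm} {\sc J. Glimm}, Type I C$^*$-algebras. {\it Ann. of Math.} {\bf 73} (1961), 572--612.

\bibitem{ioana} {\sc A. Ioana}, Orbit inequivalent actions for groups containing a copy of $\F_2$. {\it Invent. Math.} {\bf 185} (2011), 55--73. {\tt arXiv:math/0701027}

\bibitem{IPP} {\sc A. Ioana, J. Peterson and S. Popa}, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups. {\it Acta Math.} {\bf 200} (2008), 85--153.

\bibitem{IV} {\sc A. Ioana and S. Vaes}, Rigid actions need not be strongly ergodic. {\tt arXiv:1006.4502}

\bibitem{kechris} {\sc A.S. Kechris}, Global aspects of ergodic group actions. {\it Mathematical Surveys and Monographs} {\bf 160}, Amer. Math. Soc., Providence, 2010.

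\bibitem{MT} {\sc B.D. Miller and A. Tserunyan}, Edge sliding and ergodic hyperfinite decomposition. {\tt arXiv:1710.06019}

\bibitem{MS} {\sc N. Monod and Y. Shalom}, Orbit equivalence rigidity and bounded cohomology. {\it Ann. of Math.} {\bf 164} (2006), 825--878.

\bibitem{MvN} {\sc F.J. Murray and J. von Neumann}, On rings of operators, IV. {\it Ann. of Math.} {\bf 44} (1943), 716--808.

\bibitem{OW} {\sc D.S. Ornstein and B. Weiss}, Ergodic theory of amenable group actions, I. {\it Bull. Amer. Math. Soc. (N.S.)} {\bf 2} (1980), 161--164.

\bibitem{P-sing} {\sc S. Popa}, Singular maximal abelian $*$-subalgebras in continuous von Neumann algebras. {\it J. Funct. Anal.} {\bf 50} (1983), 151--166.

\bibitem{P-Betti} {\sc S. Popa}, On a class of type II$_1$ factors with Betti numbers invariants. {\it Ann. of Math.} {\bf 163} (2006), 809--899.

\bibitem{P-strong1} {\sc S. Popa}, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. {\it Invent. Math.} {\bf 165} (2006), 369--408.

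\bibitem{P-strong2} {\sc S. Popa}, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, II. {\it Invent. Math.} {\bf 165} (2006), 409--451.

\bibitem{P-gap} {\sc S. Popa}, On the superrigidity of malleable actions with spectral gap. {\it J. Amer. Math. Soc.} {\bf 21} (2008), 981--1000.

\bibitem{PV-Bern} {\sc S. Popa and S. Vaes}, Strong rigidity of generalized Bernoulli actions and computations of their symmetry groups. {\it Adv. Math.} {\bf 217} (2008), 833--872.

\bibitem{PV-F} {\sc S. Popa and S. Vaes}, Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group. {\it J. Amer. Math. Soc.} {\bf 23} (2010), 383--403. {\tt arXiv:0803.3351}

\bibitem{PV-fund} {\sc S. Popa and S. Vaes}, On the fundamental group of II$_1$ factors and equivalence relations arising from group actions. In {\it Quanta of Maths}, Clay Math. Proc. {\bf 11}, Amer. Math. Soc., 2010, pp.\ 519--541. {\tt arXiv:0810.0706}

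\bibitem{PV-Cartan} {\sc S. Popa and S. Vaes}, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups. {\it Acta Math.} {\bf 212} (2014), 141--198.

\bibitem{PV-emb} {\sc S. Popa and S. Vaes}, W$^*$-rigidity paradigms for embeddings of II$_1$ factors. {\it Comm. Math. Phys.} {\bf 395} (2022), 907--961.

\bibitem{thoma} {\sc E. Thoma}, Eine Charakterisierung diskreter Gruppen vom Typ I. {\it Invent. Math.} {\bf 6} (1968), 190--196.

\bibitem{V-bim} {\sc S. Vaes}, Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008), 743--788.

\bibitem{V-lc} {\sc S. Vaes}, Every locally compact group is the outer automorphism group of a II$_1$ factor. {\tt arXiv:2403.20299}

\end{thebibliography}
\end{document}
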